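\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\q}{\mathbf q}
\newcommand{\az}{\mathfrak a_0}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\epsilon}
\allowdisplaybreaks

\begin{document}
\title[Huang--Yang expansion at all temperatures]{The Huang--Yang expansion of the Fermi pressure to all orders, uniformly in the temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pressure and the density of a three-dimensional dilute Fermi gas are shown to have asymptotic expansions to all orders in $\kappa=\max(\mu,T)^{1/2}$ and $\ln\kappa$. The interaction is any repulsive radial potential of finite range, and hard cores are allowed. The remainders are uniform in the fugacity, from the classical regime through the Fermi temperature down to $T=0$. In the degenerate regime the second order formula holds with error $O(\rho^{8/3})$, the order of the next term. This extends a theorem of Chen, Wu and Zhang, which gives the second order for smooth potentials and $T\ll\rho^{5/6}$.
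\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The low density expansion of the repulsive Fermi gas goes back to Huang and Yang \cite{HY}. For spin $\frac12$, density $\rho$ and scattering length $\az$, they found the ground state energy density
\begin{equation}\label{HY}
e(\rho)=\tfrac35(3\pi^2)^{\frac23}\rho^{\frac53}+2\pi\az\rho^2+\tfrac{12}{35}(11-2\ln2)3^{\frac13}\pi^{\frac23}\az^2\rho^{\frac73}+\cdots.
\end{equation}
Lee and Yang \cite{LY} computed the corresponding terms at positive temperature. The series is expected to continue in powers of $\rho^{1/3}$, with logarithms from the fourth correction on. See \cite{HF} for a formal derivation by effective field theory.

The first correction was proved by Lieb, Seiringer and Solovej \cite{LSS} at $T=0$. Seiringer \cite{S} proved it for $T\lesssim T_F$, where $T_F\sim\rho^{2/3}$ is the Fermi temperature. Both works allow hard cores, and Lauritsen \cite{La} sharpened the upper bound at $T=0$. Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2} proved \eqref{HY} for square integrable potentials. A two-dimensional upper bound was obtained in \cite{HSS}.

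The closest earlier work is that of Chen, Wu and Zhang \cite{CWZ}. For smooth potentials and $T\lesssim\rho^{5/6+d}$, $0<d\le\frac19$, they determine the pressure up to $O(\rho^{7/3+d/400})$ and deduce the first correction to the density. We remove their restrictions on the temperature and on the smoothness of the potential, and continue both expansions to every order.

\subsection{The Model \& the Range of Parameters}
Fermions with $\q\ge1$ spin states move on the torus $\Lambda_L$ of side $L$, with Hamiltonian $H=\bigoplus_NH_N$,
\[
H_N=-\sum_{j=1}^N\Delta_{x_j}+\sum_{i<j}v(x_i-x_j).
\]
The potential $v:\R^3\to[0,\infty]$ is measurable and radial, vanishes for $|x|>R_0$, and has scattering length $\az$. The operator $H_N$ is defined by its quadratic form. The pressure is
\[
P(\beta,\mu)=\lim_{L\to\infty}\frac{\ln Z}{\beta L^3},\qquad Z=\tr e^{-\beta(H-\mu\mathcal N)},\qquad \beta=1/T.
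\]
See \cite{S} and its references for the existence of the limit. We define $P(\infty,\mu)$ by letting $\beta\to\infty$, and write $\rho_\pm$ for the one-sided derivatives of $P$ in $\mu$. For $v=0$ we write $Z_0$, $P_0$, $\rho_0$.

Our small parameter is the typical momentum
\[
\kappa=\max(\mu,T)^{1/2}.
\]
If $\beta\mu$ is bounded below, that is, if $T\lesssim T_F$, then $\kappa\sim\rho_0^{1/3}$. With $e_k=k^2-\mu$ and $n_k=(1+e^{\beta e_k})^{-1}$, put
\begin{gather*}
G_+(t,x)=\int(1-n_k)e^{-te_k+ikx}\frac{dk}{(2\pi)^3},\qquad
G_-(t,x)=\int n_ke^{te_k+ikx}\frac{dk}{(2\pi)^3},\\
\mathcal I(\beta,\mu)=\int_0^\infty\Big(1_{t<\beta/2}\int_{\R^3}G_+^2G_-^2\,dx-\frac{\rho_0^2}{\q^2(8\pi t)^{3/2}}\Big)dt .
\end{gather*}
The last integrand is $O(t^{-1/2})$ as $t\to0$.

\subsection{Main Theorem}
\begin{theorem}[Huang--Yang expansion to all orders]\label{main}
There are functions
\[
P_n(\beta,\mu)=\rho_0^2\,\kappa^{n-1}\sum_{j=0}^{2n}f_{n,j}(\beta\mu)(\ln\kappa)^j,\qquad n\ge1,
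\]
smooth in $\mu$, with $f_{n,j}$ bounded and continuous on $(-\infty,+\infty]$, such that the following holds. For every $N\ge0$ there are $C,\kappa_0>0$, depending only on $N,v,\q$, such that for all $0<\beta\le\infty$ and $\mu\in\R$ with $0<\kappa\le\kappa_0$,
\begin{align}
\Big|P-P_0-\sum_{n=1}^NP_n\Big|&\le C\rho_0^2\,\kappa^N|\ln\kappa|^{2N+2},\label{pressure}\\
\Big|\rho_\pm-\rho_0-\sum_{n=1}^N\partial_\mu P_n\Big|&\le C\rho_0\,\kappa^{N+1}|\ln\kappa|^{2N+2}.\label{density}
\end{align}
The first three terms contain no logarithm, and for $N\le2$ the logarithms in these bounds can be omitted. Moreover,
\begin{align}
P_1&=-4\pi\az\big(1-\tfrac1\q\big)\rho_0^2,\label{P1}\\
P_2&=\tfrac12(8\pi\az)^2\Big[\big(1-\tfrac1\q\big)^2\rho_0^2\,\partial_\mu\rho_0+\q(\q-1)\,\mathcal I(\beta,\mu)\Big],\label{P2}\\
P_3&=\az^3\rho_0^2\kappa^2\,\mathfrak f(\beta\mu)+\mathfrak b\,\rho_0P_0,\label{P3}
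\end{align}
where the function $\mathfrak f$ does not depend on $v$, and the constant $\mathfrak b$ does not depend on $\beta,\mu$.
\end{theorem}

\begin{remark}
At $\beta=\infty$, integration over $t$ turns $\mathcal I$ into the Huang--Yang integral, which is evaluated in \cite{GHNS1}. Together with \eqref{holder} below, the case $N=2$ therefore gives the pressure formula of \cite[Theorem 1.1]{CWZ} with error
\[
O\big(\rho_0^{8/3}+\rho_0^{7/3}(\beta\mu)^{-1/2}\big),\qquad\beta\mu\ge1.
\]
That formula thus holds up to $o(\rho_0^{7/3})$ whenever $T/T_F\to0$. The threshold $\rho_0^{5/6}$, described in \cite{CWZ} as necessary, is not needed.
\end{remark}

\begin{remark}
Each $P_n$ is a finite sum of Feynman integrals. We do not evaluate $\mathfrak f$, $\mathfrak b$ or the later terms, and we do not claim that the series converges. The bound $2n$ on the power of the logarithm is not optimized.
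\end{remark}

\subsection{Outline of the Proof}
We write $Z/Z_0$ as a Grassmann integral and perform it in three renormalizations.

The \emph{collision renormalization} sums all repeated collisions over a fixed time interval much longer than $R_0^2$. Even for a hard core, the result is a weak interaction. Its starting point is the use of Ursell operators in \cite{LY} and of Brownian paths in \cite{Gi}.

The \emph{scaling renormalization} follows this interaction up to the length $1/\kappa$. Here the Polchinski equation \cite{Po} produces the powers and the logarithms.

The \emph{Fermi surface renormalization} treats the remaining modes when $T$ is at least an arbitrary power of $\kappa$. Lower temperatures follow by convexity. Fixing the Fermi surface by a counterterm is standard in perturbation theory \cite{FT,Sa}. The difficulty is to bound the remainder, because in three dimensions the usual $L^1$ estimates lose a power of $T$ at each order; see \cite{DMR,Lo}.

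From \cite{ABDG,DFG} we borrow the use of operator valued fields together with an approximate solution of the flow equation. We measure these fields by local $L^2$ norms of their gradients, which loses only powers of $\ln T$. Lemma \ref{odd} converts such norms into operator norms. It extends an anticommutator argument known for cubic operators \cite[Section 5.1]{Ch}.

Section \ref{tools} contains the tools and Section \ref{props} states the three renormalizations. Theorem \ref{main} is deduced in Section \ref{proofmain}, and the three propositions are proved in Sections \ref{coll}--\ref{fermi}.

\section{Grassmann Integrals and Two Inequalities}\label{tools}
We write $(\E_CF)(\psi)=\int F(\psi+\zeta)\,d\mu_C(\zeta)$ for Gaussian Grassmann convolution, so that $\E_{C+C'}=\E_C\E_{C'}$. Momenta are $p=(\omega,k)$. We fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

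\subsection{The Partition Function}
Choosing $\sqrt\tau$ as the unit of length replaces $R_0$ by $R_0/\sqrt\tau$ and $\beta$ by $\beta/\tau$. We may therefore take $R_0$ as small as we wish. We assume that $\beta\ge3$ is then an integer; this is removed in Section \ref{unif}. Put $z=e^\mu$, which may be complex.

For paths $\gamma_1,\dots,\gamma_N:[0,1]\to\Lambda_L$ let
\begin{equation}\label{ursell}
\mathfrak u(\gamma)=\sum_{A\subset\{1,\dots,N\}}(-1)^{N-|A|}\exp\Big(-\sum_{i<j\in A}\int_0^1v(\gamma_i-\gamma_j)\,dt\Big).
\end{equation}
Two paths \emph{collide} at time $t$ if they are then within distance $R_0$. We have $|\mathfrak u|\le2^N$, and $\mathfrak u=0$ unless each path collides with another. Also $\mathfrak u$ factorizes over groups of paths that do not collide with each other.

Let $\cU_N$ be the operator with kernel $z^N\int\mathfrak u\,d\mathbb W$, compressed to antisymmetric functions. Here $\mathbb W$ is the conditional Wiener measure generated by $\Delta$. Let $\cU(\bar\psi,\psi)$ be the coherent state kernel of $\bigoplus_N\cU_N$. Its coefficients are the matrix elements between Slater determinants, so their $\ell^2$ norm is the Hilbert--Schmidt norm.

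By the Feynman--Kac formula and M\"obius inversion, $z^{\mathcal N}e^{-H}$ has coherent state kernel $e^{\langle\bar\psi,ze^\Delta\psi\rangle}\cU(\bar\psi,\psi)$. Unbounded $v$ are covered by monotone convergence. Taking the trace of the $\beta$-th power gives
\begin{equation}\label{rep}
Z/Z_0=(\E_{G-\mathbf 1}\mathcal G)(0),\qquad \mathcal G=\E_{\mathbf 1}\prod_{t=0}^{\beta-1}\cU(\bar\psi_{t+1},\psi_t).
\end{equation}
Fields and covariances are antiperiodic in $t$, $\mathbf 1=\delta_{t,0}\delta(x)$, and
\[
G(t)=z^te^{t\Delta}(1+z^\beta e^{\beta\Delta})^{-1},\qquad0\le t<\beta.
\]
Formula \eqref{rep} is elementary for finitely many modes. It passes to the limit because $G-\mathbf 1$ has summable Fourier coefficients and $\sum_NA^N\|\cU_N\|_{\rm HS}<\infty$ for all $A$, by Lemma \ref{pauli}.

\subsection{The Tree Bound}
Let $W=\sum_nW_n$, where $W_n$ has degree $n$ in each of $\bar\psi,\psi$. Fix a translation invariant metric on space-time, possibly zero. Let $\|W_n\|$ be the integral of $|W_n|e^{\diam}$ over all arguments of the kernel but one, maximized over the remaining one. For $n=0$ divide $|W_0|$ by the space-time volume. Put $\|W\|_h=\sum_nh^{2n}\|W_n\|$.

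\begin{lemma}\label{tree}
Let $C$ be a translation invariant covariance,
\[
b^2=\frac1{\beta L^3}\sum_p|\hat C(p)|,\qquad\alpha=\int|C(x)|e^{{\rm dist}(x,0)}dx .
\]
If $h\ge b$, the truncated expectations satisfy
\[
\frac1{l!}\|\E_C^T(W^{(1)},\dots,W^{(l)})\|_h\le(\alpha/h^2)^{l-1}\prod_i\|W^{(i)}\|_{4h}.
\]
In particular $\ln\E_Ce^W=\sum_l\E^T_C(W,\dots,W)/l!$ converges if $\alpha\|W\|_{4h}<h^2$.
\end{lemma}
\begin{proof}
This is the standard estimate of \cite{Le,GM}. The Brydges--Battle--Federbush formula writes $\E^T_C$ as a sum over spanning trees of contractions. The other contractions form an averaged Gram determinant, bounded by $b$ per field. Each tree line gives a factor $\alpha$. There are $(l-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. Hence a vertex with $2n$ fields and degree $d$ contributes at most
\[
d\binom{2n}d(h+b)^{2n-d}\le h^{-d}\binom{2n}{d}(2h)^{2n}.
\]
Use $\sum d_i=2(l-1)$ and sum over the $d_i$.
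\end{proof}

\subsection{Odd Operators}
Let $\mathfrak A$ be the algebra generated by finitely many creation operators $a_j^*$, with the operator norm. It is a Grassmann algebra, with left derivatives $\partial_j$. We add generators to $\mathfrak A$ when needed, which changes no norms.

\begin{lemma}\label{odd}
If $F\in\mathfrak A$ is odd and has degree at most $d$, then
\[
\|F\|^2\le C_d\Big\|\sum_j(\partial_jF)(\partial_jF)^*\Big\|,
\]
where $C_d$ does not depend on the number of generators.
\end{lemma}
\begin{proof}
For $J=(j_1,\dots,j_l)$ put $F_J=\partial_{j_1}\cdots\partial_{j_l}F$. Let $S_l(s)=\sum_JF_J(sa^*)F_J(sa^*)^*\ge0$. Since $F$ is odd, Wick's theorem gives
\[
F^*F+FF^*=\sum_{l=1}^d\frac{(-1)^{l+1}}{l!}S_l(1).
\]
Let $b_j$ be new modes and $0\le s\le1$. The substitution $a_j\to sa_j+\sqrt{1-s^2}\,b_j$ preserves the anticommutation relations, hence norms. Apply it to $S_1(1)$ and take the expectation in the state with all $b_j$ occupied. The result is $\sum_{l\ge0}(1-s^2)^lS_{l+1}(s)/l!$. All terms are positive, so $\|S_l(s)\|\le C_d\|S_1(1)\|$ for $s\le\frac12$. As $S_l$ is a polynomial of degree at most $2d$, interpolation gives such a bound at $s=1$.
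\end{proof}

\section{Effective Interactions and Main Propositions}\label{props}
In the first two propositions, constants depend on $v$ only through the stated bound on $R_0$. We use the metrics $d_r=|t|/r^2+|x|/r$.

\subsection{Collision Renormalization}
\begin{proposition}\label{prop1}
Let $h,\eta>0$. If $R_0$ is small enough, then for all $\beta,L\ge3$ and $|z|\le e$ we have $\mathcal G=e^W$, where $W$ is analytic in $z$ and $\|W\|_h\le\eta$ in the metric $d_1$.
\end{proposition}

\subsection{Scaling Renormalization}
Put
\[
c_r(t)=1_{t\ge1}\chi(t/r^2)z^te^{t\Delta},\qquad z_r=r^{1/(40r^2)}.
\]
Let $\mathcal M$ be the class of smooth functions of the momenta and of $m\in\mathbb C$, $|m|\le1$, that are analytic in $m$ and whose derivatives are all polynomially bounded. We write $f=O_{\mathcal M}(r^{-N})$ if, for every $\eta>0$, each derivative of $f$ is bounded by $Cr^{-N+\eta}(1+|p|)^C$.

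\begin{proposition}\label{prop2}
Let $r_*$ be large and $R_0$ small. For $r\ge r_*$, $\beta\ge40r^2$, $L\ge r$ and $|z|\le z_r$, we have $\E_{c_r}\mathcal G=e^{W_r}$, where $W_r$ is analytic in $z$. In the metric $d_r$:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\|W_{r,0}\|\le C$, and $r^{5-3n}\|W_{r,n}\|\le r^{-n/2}(\ln r)^C$ for all $n\ge1$.
\item There are rotation invariant kernels $W^\infty_{r,n}$ on $\mathbb Z\times\R^3$, zero for $n\le1$, which obey \textup{(a)} for $|z|<z_r$. If $|\mu|\le r^{-2}$ and $L$ is large, their periodizations (antiperiodic in time) differ from $W_{r,n}$ by at most $r^{C_n-\beta/(80r^2)}$ in norm.
\item The rescaled Fourier transforms
\[
w_n(r;p,m)=r^{5-3n}\hat W^\infty_{r,n}(\omega/r^2,k/r)\big|_{\mu=m/r^2},
\]
defined where momentum is conserved, satisfy for every $N$
\[
w_n=\sum_{j=1}^Nr^{-j}w_{n,j}+O_{\mathcal M}(r^{-N-1}).
\]
Here $w_{n,j}$ is a polynomial in $\ln r$ of degree at most $2j-n$ with coefficients in $\mathcal M$. It vanishes if $n>2j$.
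\item The quartic term comes from a two-body kernel that is independent of spin and of $\q$. Its first three coefficients are
\[
-\mathfrak g,\qquad\mathfrak g^2\Pi,\qquad-\mathfrak g^3\Pi^2+\mathfrak p,\qquad\text{where }\ \Pi=\int_0^\infty\frac{\chi(t)^2e^{-tE}-1}{(8\pi t)^{3/2}}dt .
\]
Here $\mathfrak g$ is a constant, $E=-i(\omega_1+\omega_2)+\frac12(k_1+k_2)^2-2m$, and $\mathfrak p$ is a multiple of $E$ plus a quadratic form in the spatial momenta.

For $n\ge3$ and $j\le3$, $w_{n,j}$ is $\mathfrak g^j$ times a function independent of $v$ and $r$. For $j\le2$ these vanish, except for $w_{3,2}$. That is the tree with two vertices $-\mathfrak g$ joined by the line $1_{t>0}\chi(t)e^{t(\Delta+m)}$.
\end{enumerate}
\end{proposition}

\subsection{Fermi Surface Renormalization}
Now time is continuous, the temperature is $0<\vt\le\frac1{20}$, and $\ell=\ln(1/\vt)$. Put
\[
D=-i\omega+k^2-1,\qquad\hat C_\eps=\chi(2|D|/\eps)/D,\qquad\theta_2=\chi(4|D|).
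\]
Call an interaction of bounded degree \emph{regular} if it has real kernels, is invariant under translations and $U(\q)$, and has Fourier transforms as follows. They are restrictions of smooth, rotation invariant functions that do not depend on $L$, are supported where all momenta obey $|D|\le\frac12$, and have all derivatives bounded uniformly in $\vt$. Norms $\|\cdot\|_h$ are now taken with the zero metric.

\begin{proposition}\label{prop3}
Let $V^{\rm in}(y,\sigma)$ be a polynomial of degree at most $K$ in $(y,\sigma)\in\R^4\times\R$, with regular coefficients and $V^{\rm in}(0,0)=0$. Suppose that the coefficient of a monomial of degree $j$ has degree at most $4j$ in the fields, and that the coefficient of $\sigma$ is $-2\langle\bar\psi,k^2\theta_2\psi\rangle$.

Then there are constants $h,C,g_0$, independent of $\vt$, and real polynomials $\sigma(y)$, $F(y)$ of degree at most $K$, vanishing at $0$, with coefficients bounded by $C\ell^C$, such that the following holds. Let $g=|y|\le g_0$ and $g^K\le\vt^{10}$. Let $\cR$ involve only modes with $|D|\le1$, and let $\|\cR\|_h\le g^K$ for large $L$. Then
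\[
\limsup_{L\to\infty}\Big|\frac\vt{L^3}\ln\big|\big(\E_{C_1}e^{V^{\rm in}(y,\sigma(y))+\cR}\big)(0)\big|-F(y)\Big|\le Cg^{K/2}.
\]
\end{proposition}

\section{Proof of the Main Theorem}\label{proofmain}
\subsection{Passage to the Physical Scale}
Fix an order $K$. Write $\mu=m\lambda^2$ and $T=\vt\lambda^2$, with $\lambda$ small, $m$ bounded and $0<\vt\le1$. Choose $r^2=1/(K_1\lambda^2)$, where $K_1$ is a large constant depending on $K$ and on the bound for $m$. Take $1/\lambda$ as the unit of length, so that the time lattice has spacing $\lambda^2$.

By \eqref{rep}, $Z/Z_0=(\E_\Gamma e^{W_r})(0)$ with $\Gamma=G-\mathbf 1-c_r$. Integration by parts shows that $\Gamma$ is the restriction to the lattice of the smooth covariance
\[
\hat\Gamma=\frac{\phi(D_m)}{D_m},\qquad D_m=-i\omega+k^2-m,\qquad\phi(D)=-\int\chi'(t)e^{-tD/K_1}dt .
\]
Here $\phi(0)=1$, and $\phi(D_m)$ is a Schwartz function of $p$.

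\begin{lemma}\label{macro}
Let $\hat\Gamma'$ be a Schwartz function depending smoothly on $m$, and let $\theta\in C_c^\infty$ be a multiplier. For fixed $h$, small $\lambda$ and large $L$,
\[
\cW(\psi):=\ln(\E_{\Gamma'}e^{W_r})(\theta\psi)=\sum_{n=1}^K\sum_{j=0}^{2n}\lambda^n(\ln\lambda)^j\,\cW^{n,j}+O(\lambda^{K+1/2})
\]
in $\|\cdot\|_h$. Each $\cW^{n,j}$ has degree at most $4n$. Its Fourier transforms are independent of $L$, compactly supported, and smooth in $(p,m)$ uniformly in $\vt$.
\end{lemma}
\begin{proof}
In the new units, Proposition \ref{prop2}(a) bounds $W_{r,n}$ by $C^n\lambda^{n/2}|\ln\lambda|^C$ for $n\ge1$. By Lemma \ref{tree}, up to $O(\lambda^{K+1})$ only finitely many kernels and truncated expectations matter. Since $\beta/r^2\ge K_1$, part (b) lets us replace these kernels by $W^\infty_{r,n}$.

A finite sum of connected Feynman graphs remains. At a vertex, frequency is conserved modulo $2\pi\lambda^{-2}$. Terms without exact conservation have a line with $|\omega|\ge c\lambda^{-2}$, and are smaller than any power of $\lambda$. In the other terms, route the momenta through a spanning tree and insert the expansion (c). Each loop momentum carries a Schwartz function, so all sums converge together with their derivatives. As $L\to\infty$, the spatial sums become integrals. The external momenta lie in the support of $\theta$, so bounds on finitely many derivatives give the bound in $\|\cdot\|_h$.
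\end{proof}

\subsection{Fugacity Bounded Above}\label{high}
Take $\vt=1$, so that $m=\beta\mu$. Let $m$ lie in a bounded real interval or on the segment $-1+i[-\pi,\pi]$. Then $|D_m|\ge1$ at all Matsubara frequencies, so Lemma \ref{macro} applies with $\Gamma'=\Gamma$ and $\theta=0$. It gives, for large $L$,
\begin{equation}\label{highT}
\frac{\ln(Z/Z_0)}{\lambda^5\beta L^3}=\sum_{n=1}^K\sum_{j=0}^{2n}\lambda^n(\ln\lambda)^j\,\tilde f_{n,j}(m)+O(\lambda^{K+1/2}),
\end{equation}
with $\tilde f_{n,j}$ smooth. Asymptotic expansions are unique, so these functions do not depend on $K$ or $K_1$. This defines $P_n$ for $\beta<\infty$.

Now let the fugacity $\mathfrak z=e^m$ range over the disc $|\mathfrak z|\le1/e$. There the constants $\alpha,b$ of $\Gamma$ are uniformly bounded, so $Z\ne0$ by Lemma \ref{tree}. The left side of \eqref{highT} is therefore analytic in $\mathfrak z$, and it vanishes to second order at $0$. Comparing Fourier coefficients on the boundary circle shows that each $\tilde f_{n,j}$ extends to the disc with the same properties. By the maximum principle, \eqref{highT} holds in the disc with error $O(|\mathfrak z|^2\lambda^{K+1/2})$. Note that $\rho_0\sim\mathfrak z\lambda^3$ for $0<\mathfrak z\le1/e$.

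\subsection{Low Temperature}\label{low}
Let $\vt\le\frac1{20}$ and $m=1+\lambda u$ with $|u|\le1$. Apply Lemma \ref{macro} with
\[
\theta=\chi(16|D|),\qquad\hat\Gamma'=(\phi(D_m)-\theta^2)/D_m .
\]
This symbol is smooth because $\phi(0)=1$ and $\theta=1$ near the zeros of $D_m$. We get $Z/Z_0=(\E_{1/D_m}e^\cW)(0)$.

To move the Fermi surface, dilate the box by $s=1+\sigma$, with $\sigma$ small. Then $D_m$ becomes $D+\nu$, where $\nu=(s^2-1)k^2-\lambda u$. The interaction becomes $\cW_s$, with transforms $s^{3n-3}\hat\cW_n(\omega,sk)$, and it involves only modes on which $\theta_2=1$. Hence
\begin{equation}\label{shift}
\frac Z{Z_0}=\prod_p\Big(1+\frac{\theta_2\nu}D\Big)^{-\q}\Big(\E_{C_1}e^{\cW_s-\langle\bar\psi,\theta_2\nu\psi\rangle}\Big)(0).
\end{equation}
Put $y=(\lambda,\lambda\ln\lambda,\lambda\ln^2\lambda,\lambda u)$. For $j\le2n$, $\lambda^n(\ln\lambda)^j$ is a monomial of degree $n$ in $y$. Expand the exponent in \eqref{shift} to total order $K$ in $(y,\sigma)$. This gives a polynomial $V^{\rm in}$ as in Proposition \ref{prop3}. Choose $\sigma=\sigma(y)$. If $g^K\le\vt^{10}$, the remainder is $O(g^{K+1/2})$, and the proposition applies.

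The other contributions to the pressure are smooth in $(\sigma,m)$, uniformly in $\vt$. For the product in \eqref{shift}, write $|D+\theta_2\nu|^2=\omega^2+e^2$ and use $e$ as the radial variable. The parameters then appear only in a smooth Jacobian, and $\vt\sum_{|\omega|\le1}\int_{-1}^1|\ln(\omega^2+e^2)|\,de$ is bounded. For $P_0$, use
\[
\lambda^{-5}P_0={\rm const}\int(m+\vt x)_+^{5/2}\cosh^{-2}(x/2)\,dx,
\]
and integrate by parts in the exponentially small region $x\le-1/(2\vt)$.

Since $K$ is arbitrary, we conclude that for all $N,N'$, small $\lambda$ and $\lambda^{N'}\le\vt\le\frac1{20}$,
\begin{equation}\label{lowT}
\lambda^{-5}P\Big(\frac1{\vt\lambda^2},\lambda^2(1+\lambda u)\Big)=\sum_{n=0}^N\lambda^nQ_n(\vt;\ln\lambda,u)+O(\lambda^{N+1/2}).
\end{equation}
Here $Q_n$ is a polynomial of degree at most $2n$ in $\ln\lambda$ and at most $n$ in $u$, with coefficients $O(\ell^C)$.

\subsection{Proof of \eqref{pressure} and \eqref{density}}\label{unif}
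So far $\beta\in\tau\mathbb N$ in the original units. All constants are uniform for $\tau\in[\tau_0,2\tau_0]$, with $\tau_0$ large and fixed. If $\tau/\tau_0$ is rational, the expansions for $\tau$ and $\tau_0$ both hold along a common sequence $\beta\to\infty$, so their coefficients agree. Thus one expansion holds for all large $\beta\in\tau_0\mathbb Q$, and by continuity for all large $\beta$.

Next we extend \eqref{lowT} to $\vt=0$. The pressure is increasing and convex in $T$, and $0\le P\le P_0$. Hence the left side of \eqref{lowT} is uniformly Lipschitz in $\vt$. Let $\vt$ be small, $\vt/2\le\vt'\le\vt$ and $N=4n+4$. Subtract the expansions at $\vt$ and $\vt'$ for $\lambda=x\vt^{1/N}$, $1\le x\le2$. The two sums differ by $O(\vt)$. The functions $x^i(\ln x)^ju^l$ are linearly independent, so coefficientwise
\begin{equation}\label{holder}
|Q_n(\vt)-Q_n(\vt')|\le C\vt^{1-n/N}\ell^C\le C\vt^{1/2}.
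\end{equation}
By dyadic summation, $Q_n$ is bounded and has a limit $Q_n(0)$, and the last bound holds for all $0\le\vt'\le\vt$. If $\vt<\lambda^{2N+2}$, replacing $\vt$ by $\lambda^{2N+2}$ changes both sides of \eqref{lowT} by $O(\lambda^{N+1/2})$. So \eqref{lowT} holds uniformly for $0\le\vt\le\frac1{20}$.

By uniqueness, the coefficient of $u^l$ in $\lambda^{5+n}Q_n$ is $\lambda^{3l}\partial_\mu^lP_{n-l}/l!$. At $\beta=\infty$ the case $l=0$ is the definition of $P_n$. Together with Section \ref{high}, this shows that $P_n$ and $\kappa^2\partial_\mu P_n$ have the form stated in the theorem, with bounded coefficients. Expanding one order further gives \eqref{pressure}.

For \eqref{density}, use convexity in $\mu$, as in \cite{S,CWZ}. Suppose a convex function on $[-1,1]$ is within $\delta\le1$ of a function with bounded second derivative. Difference quotients with step $\sqrt\delta$ show that their derivatives at $0$ differ by $O(\sqrt\delta)$. Apply this to \eqref{lowT} as a function of $u$. In the range of Section \ref{high}, apply it to $P/(\lambda^5e^{m_0})$ as a function of $m$ near $m_0$. Since $\delta$ is an arbitrary power of $\lambda$, \eqref{density} follows.

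\subsection{The First Three Terms}
We insert Proposition \ref{prop2}(d) into the graphs of Section \ref{high}. No logarithm occurs up to third order.

The first order vertex is $-\frac{\mathfrak g}2\int(\bar\psi\psi)^2$, and $\Gamma(0)=-\rho_0/\q$. So $P_1=-\frac{\mathfrak g}2(1-\frac1\q)\rho_0^2$. For $\q=2$ and fixed fugacity, \cite[Theorem 1]{S} states that $P=P_0-2\pi\az\rho_0^2+o(\rho_0^2)$. Since $\mathfrak g$ does not depend on $\q$, we get $\mathfrak g=8\pi\az$ and \eqref{P1}.

For $P_2$, consider the vacuum graphs with two contact vertices joined by free thermal propagators $c+\Gamma$, where $c=1_{t>0}\chi(K_1t)e^{t(\Delta+m)}$. The terms with no line $c$ are the second truncated expectation of the contact vertex. Those with one line $c$ are the expectation of $w_{3,2}$. Two opposite lines $c$ give zero. The terms with two parallel lines $c$, after the subtraction in $\Pi$, are the expectation of $w_{2,2}$. So $P_2$ is the sum of these graphs with that subtraction.

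The graph with two joining lines and two tadpoles is $\frac12\mathfrak g^2(1-\frac1\q)^2\rho_0^2\partial_\mu\rho_0$. The graph with four joining lines is
\[
\tfrac14\q(\q-1)\mathfrak g^2\int_0^\beta\!\!\int G_+^2G_-^2\,dx\,dt,
\]
subtracted at both endpoints. Its integrand is symmetric about $\beta/2$, which gives \eqref{P2}. For $t\le\beta/2$ the transforms of $G_\pm$ are bounded by $e^{-t|e_k|}$, so the inner integral is $O(t^{-3})$ for large $t$. Dominated convergence extends \eqref{P2} to $\beta=\infty$.

At third order, everything is $\mathfrak g^3$ times a quantity independent of $v$, except the expectation of $\mathfrak p$. We have $\sum_\omega\hat\Gamma=-n_k$ and $\sum_\omega D_m\hat\Gamma=0$, the latter because $\chi'$ is supported in $[1,2]$. So this expectation is the integral of $n_{k_1}n_{k_2}$ against a fixed quadratic form in $k_1,k_2$. The free kinetic energy density is $\frac32P_0$, so the result is a constant times $\rho_0P_0$. This proves \eqref{P3} and Theorem \ref{main}.\qed

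\section{Collision Renormalization}\label{coll}
Assume $R_0<1$, and cut $\Lambda_L$ into equal closed cubes, called cells, of side between $1$ and $2$. For a nonempty set $X$ of cells, let $\cU^X$ be the contribution to $\cU$ from families of paths that meet exactly the cells of $X$.

\begin{lemma}\label{pauli}
The trace norm satisfies $\|\cU^X_N\|_{\rm tr}\le2^{|X|}(C|X|)^N/N!$.
\end{lemma}
\begin{proof}
By inclusion and exclusion, $\cU_N^X$ is a signed sum of $2^{|X|}$ operators. In each, the paths are confined to the interior of a union of cells of $X$. Each term of \eqref{ursell} then gives the tensor product of an interacting and a free Dirichlet semigroup, acting on $n$ and $N-n$ particles. Since $v\ge0$, its trace on $\wedge^n\otimes\wedge^{N-n}$ is at most $(C|X|)^N/(n!(N-n)!)$. That space contains $\wedge^N$.
\end{proof}

\begin{lemma}\label{rare}
There is a constant $C$ such that, for every $B$ and all small enough $R_0$, $\|\cU^X_N\|\le C^Ne^{-B|X|/4}$.
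\end{lemma}
\begin{proof}
Run $N$ independent Brownian paths from arbitrary points $x_i$. Let $Y$ be the set of cells met, during $[0,1]$, by those paths that have a collision during $[\frac12,1]$. We claim that
\begin{equation}\label{mgf}
\mathbf E_xe^{B|Y|}\le C^N .
\end{equation}
Let $\xi_i$ be one plus the number of successive unit displacements of path $i$. It has all exponential moments. The path has diameter at most $2\xi_i$, and for $R\ge1$ its $R$-neighbourhood meets at most $C_0R^3\xi_i$ cells. Choose $R\ge1$ so that $\mathbf E\exp(2BC_0\xi_i1_{\xi_i>R})\le2$.

Assign each $x_i$ to a cell containing it. Take a maximal family $\mathcal P$ of disjoint ordered pairs that collide during $[\frac12,1]$ and whose first members start in different cells. Suppose that path $i$ collides with path $j$ during this interval. By maximality, either one of them occurs in $\mathcal P$, or $x_i$ lies in the starting cell of a first member. In every case path $i$ comes within distance $4$ of a path of $\mathcal P$. Therefore
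\[
|Y|\le C_0\sum_i\xi_i1_{\xi_i>R}+CR^3\sum_{(i,j)\in\mathcal P}(\xi_i+\xi_j).
\]
By the Cauchy--Schwarz inequality and independence,
\[
(\mathbf E_xe^{B|Y|})^2\le2^N\sum_{\mathcal P}\prod_{(i,j)\in\mathcal P}\mathbf E_x\big[1_{\rm collision}\,e^{2BCR^3(\xi_i+\xi_j)}\big].
\]
The relative position of two paths at time $\frac12$ has a bounded density. So the collision probability is at most a constant times the mean volume of a Wiener sausage of radius $R_0$, which tends to $0$ with $R_0$. A collision also forces $|x_i-x_j|\le2\xi_i+2\xi_j+1$. Hence each factor is at most $\eta e^{-|x_i-x_j|}$, where $\eta\to0$ as $R_0\to0$.

Let $N_c$ be the number of paths starting in the cell $c$, and put $\tilde N_c=\sum_je^{-{\rm dist}(c,x_j)}$. For $\eta\le1$, the sum over $\mathcal P$ is at most
\[
\prod_c(1+N_c\tilde N_c)\le\exp\sum_c(N_c+\tilde N_c)\le C^N .
\]
This proves \eqref{mgf}.

If $\mathfrak u\ne0$, every path collides in one of the two halves of $[0,1]$. So $|Y|\ge|X|/2$ holds for the paths or for their time reversals. The Cauchy--Schwarz inequality gives
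\[
\int dx\,\mathbf E_x\big[|f(\gamma(1))|\,|f'(\gamma(0))|\,1_{|Y|\ge|X|/2}\big]\le\|f\|_2\|f'\|_2\big(C^Ne^{-B|X|/2}\big)^{1/2}.
\]
The measure $dx\,\mathbf P_x$ is invariant under time reversal, and $|z^N\mathfrak u|\le(2e)^N$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Since $\|\cdot\|_{\rm HS}^2\le\|\cdot\|\,\|\cdot\|_{\rm tr}$, the two lemmas give, for any $B$ and small $R_0$,
\begin{equation}\label{HS}
\Big(\sum_N4^N\|\cU_N^X\|_{\rm HS}^2\Big)^{1/2}\le e^{-B|X|}.
\end{equation}
The left side is the $\ell^2$ norm of the coefficients of $\cU^X(\bar\psi+\bar\zeta,\psi+\zeta)$.

For a set $\mathbf X=(X_t)$ of space-time cells, put $\mathcal K(\mathbf X)=\E_{\mathbf 1}\prod_t\cU^{X_t}$, with $\cU^\emptyset=1$. Then $\mathcal G=\sum_{\mathbf X}\mathcal K(\mathbf X)$. The operation $\E_{\mathbf 1}$ contracts, up to signs, the $\bar\zeta$ index of each factor with the $\zeta$ index of the next. By the Cauchy--Schwarz inequality, the coefficients of $\mathcal K(\mathbf X)$ have $\ell^2$ norm at most $e^{-B|\mathbf X|}$. Its antisymmetric kernel of degree $l$ thus has $L^2$ norm at most $e^{-B|\mathbf X|}/\sqrt{l!}$. Each argument ranges over a set of measure at most $C|\mathbf X|$, so
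\[
\sum_lh^l\|\mathcal K_l(\mathbf X)\|_{L^1}\le2e^{(Ch^2-B)|\mathbf X|}.
\]

Call two space-time cells adjacent if they intersect in space and their times differ by at most one. Since $\mathfrak u$ factorizes and $\mathbf 1$ is local, $\mathcal K$ factorizes over connected components. So $\mathcal G$ is a polymer partition function in the commutative Banach algebra of even elements. For large $B$ the Koteck\'y--Preiss theorem \cite{KP} applies. It expresses $\ln\mathcal G$ as a convergent sum over clusters. For any fixed $C$, the total norm of the clusters through a given cell, weighted by $e^{C\cdot\text{size}}$, tends to $0$ as $B\to\infty$.

The diameter of a cluster is at most a constant times its size. Since $\mathcal G$ is translation invariant, the bound per cell gives the bound on $\|W\|_h$.
\end{proof}

\section{Scaling Renormalization}\label{scal}
We first record a consequence of the linked cluster theorem. The coefficient of $z^l$ in $W_r$ is a finite sum of Wiener integrals with bounded weights. They are taken over $l$ Brownian segments of unit duration, connected through concatenation and collisions.

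If $l<\beta$, such a configuration cannot wind around the time circle. The coefficient is then the periodization of a kernel on $\mathbb Z\times\R^3$, up to an error that vanishes as $L\to\infty$. These kernels are the Taylor coefficients of $W^\infty_r$. A closed path needs at least $\beta$ segments, and so does a single path that collides with itself. Hence $W_{r,0}$ and $W_{r,1}$ vanish to order $\beta$ at $z=0$.

\begin{proof}[Proof of Proposition \ref{prop2}\textup{(a), (b)}]
Choose scales $r_{j+1}=r_j^{21/20}$ that start in $[r_*,r_*^{21/20}]$ and end at $r$. Put $h_j=r_j^{-5/4}$. We show by induction that, in the metric $d_{r_j}$,
\begin{equation}\label{uvind}
\|W_{r_j}-W_{r_j,0}\|_{h_j}\le2^{10j}h_j^4\qquad\text{for }|z|\le z_{r_j}.
\end{equation}
Note that $2^{10j}\le(\ln r_j)^C$. For $j=0$, \eqref{uvind} follows from Proposition \ref{prop1} and Lemma \ref{tree}, if $R_0$ is small depending on $r_*$.

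Let $|z|\le z_{r_{j+1}}^2\le z_{r_j}$. The covariance $c_{r_{j+1}}-c_{r_j}$ is supported in $r_j^2\le t\le2r_{j+1}^2$, where $|z|^t\le r_{j+1}^{1/10}$. Two summations by parts bound its Fourier transform by
\[
Cr_{j+1}^{21/10}e^{-r_j^2k^2/2}\big(1+r_j^2\,{\rm dist}(\omega+\arg z,2\pi\mathbb Z)\big)^{-2}.
\]
Hence $b^2\le r_j^{-11/4}$, and direct integration gives $\alpha\le r_j^{9/4}$. So $b\le h_j/4$ and $\alpha h_j^2\le r_j^{-1/4}$, and Lemma \ref{tree} yields
\[
\|W_{r_{j+1}}-W_{r_j,0}\|_{h_j/4}\le2^{10j+1}h_j^4 .
\]
On passing to the radius $h_{j+1}$, the terms of degree at least four gain the factor $(4h_{j+1}/h_j)^4$. The quadratic term gains only $(4h_{j+1}/h_j)^2$. But on $|z|\le z_{r_{j+1}}$ the Schwarz lemma gives it the further factor $z_{r_{j+1}}^{-\beta}\le1/r_{j+1}$. This proves \eqref{uvind}. The increments of the constant term are summable, so (a) follows.

The Taylor coefficients converge as $\beta,L\to\infty$, so the bounds pass to $W_r^\infty$. By Cauchy's estimate, the terms with $l\ge\beta$ contribute at most $r^{C_n}(e^{1/r^2}/z_r)^\beta$ to either series. This gives (b).
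\end{proof}

Let $\delta_s(\omega,k,m)=(s^2\omega,sk,s^2m)$, acting on all momenta, and let $\mathcal E$ be the generator of these dilations. The \emph{weight} of a monomial is its eigenvalue under $\mathcal E$.

\begin{lemma}\label{ode}
Let $d\ge1$ be an integer, $w(r_*)\in\mathcal M$, and
\[
(r\partial_r+d+\mathcal E)w=F=\sum_{j=1}^Nr^{-j}F_j+O_{\mathcal M}(r^{-N-1}),
\]
where the $F_j$ are polynomials in $\ln r$ over $\mathcal M$. Then $w$ has an expansion of the same form. Its coefficient $f$ of order $j$ has degree at most $\deg F_j+1$, with $\deg0=-1$, and solves
\begin{equation}\label{coef}
(\partial_{\ln r}+d-j+\mathcal E)f=F_j .
\end{equation}
Two such solutions differ by a polynomial in $(p,m)$ of weight $j-d$, independent of $r$.
\end{lemma}
\begin{proof}
A Taylor coefficient of weight $e$ solves a scalar equation with operator $r\partial_r+d+e$. Direct integration gives its expansion. A new logarithm can arise only when $j=d+e$.

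After subtracting Taylor polynomials, we may assume that $w$ and $F$ vanish to order $N+1$ at the origin. Composition with $\delta_s$ then gains a factor $s^{N+1}$ in $\mathcal M$. We have
\[
w(r)=(r_*/r)^d\,w(r_*)\circ\delta_{r_*/r}+\int_{r_*/r}^1s^{d-1}F(sr)\circ\delta_s\,ds .
\]
Insert the expansion of $F$, and extend the integrals of its main terms to $s=0$. The total error is $O_{\mathcal M}(r^{-N-1})$.

Finally let $f$ solve \eqref{coef} with $F_j=0$. Its leading coefficient in $\ln r$ is smooth and homogeneous, so it is a polynomial of weight $j-d$. If $\deg f\ge1$, this polynomial lies in the range of $\mathcal E+d-j$. Functions in that range have no Taylor terms of weight $j-d$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}\textup{(c), (d)}]
By (a), the exponential weight and Cauchy's estimate in $m$, we have $w_n=O_{\mathcal M}(r^{-n/2})$. Differentiating $\E_{c_r}\mathcal G$ in $r$ gives the Polchinski equation. It holds for each Taylor coefficient in $z$, and so passes to infinite volume. In rescaled form it reads
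\begin{equation}\label{uvflow}
(r\partial_r+3n-5+\mathcal E)w_n=\mathcal Lw_{n+1}+\sum_{n_1+n_2=n+1}\mathcal B(w_{n_1},w_{n_2}).
\end{equation}
Here $\mathcal L$ joins two legs of one vertex, and $\mathcal B$ joins two vertices, by the line $-2t\chi'(t)e^{t(\Delta+m)}$. The transform of this line is a Schwartz function, so $\mathcal L$ and $\mathcal B$ preserve $\mathcal M$. In $\mathcal B$ the transform is periodized in $\omega$ with period $2\pi r^2$. Omitting the periodization costs $O_{\mathcal M}(r^{-N})$ for every $N$.

We prove (c) by induction on $N$. The case $N=0$ is known. Given order $N-1$, the terms $\mathcal B$ have expansions to order $N$, because every $w_n$ is $O_{\mathcal M}(r^{-1})$. For $n\ge2N+2$ there is nothing to prove. Lemma \ref{ode} then gives the claim by downward induction on $n$. The source at order $j$ has degree at most $2j-n-1$ in $\ln r$, which gives the bound on the degree.

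For (d), consider a configuration with only two paths. Their collision segments are simultaneous. So the two-body kernel $\mathcal T$ is a ladder of operators $\cU_2$, joined by $\Pi_r(t)=\chi(t/r^2)^2z^{2t}e^{t(\Delta_1+\Delta_2)}$, $t\ge0$. It does not involve spin, depends on the frequencies and on $\mu$ only through $E$, and satisfies
\[
\partial_r\mathcal T=\mathcal T(\partial_r\Pi_r)\mathcal T .
\]
Suppose that the two factors $\mathcal T$ do not depend on the relative momentum. After rescaling, the middle factor then acts as multiplication by
\[
\dot\Pi=-\int_0^\infty2t(\chi^2)'(t)\,e^{-tE}(8\pi t)^{-3/2}dt=(\mathcal E-1)\Pi .
\]
Now solve \eqref{coef} with $d=1$. For $j=1$ there is no source, so the solution is a constant $-\mathfrak g$. For $j=2$ the source is $\mathfrak g^2\dot\Pi$ and the solution is $\mathfrak g^2\Pi$, since rotation invariance excludes terms of weight one. For $j=3$ the source is $-2\mathfrak g^3\Pi\dot\Pi=-\mathfrak g^3(\mathcal E-2)\Pi^2$, and the free polynomial $\mathfrak p$ has weight two.

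For $n\ge3$ and $j\le3$ we have $j<3n-5$. So \eqref{coef} has a unique solution, and it creates no logarithm. The remaining claims follow from \eqref{uvflow}, by induction upward in $j$ and downward in $n$. In particular the source for $w_{3,2}$ is the scale derivative of the stated tree.
\end{proof}

\section{Fermi Surface Renormalization}\label{fermi}
In this section $\vt\le\eps\le1$ and $L\ge1/\vt$. Constants do not depend on $\vt,\eps,L$. Only the finitely many modes with $|D|\le1$ occur. The argument $x$ of a field includes the spin and the choice between $\psi$ and $\bar\psi$.

Put $\dot C=\eps\partial_\eps C_\eps$. It has the form $\eps^{-1}f(D/\eps)$ with $f\in C_c^\infty$, and we view it as an antisymmetric kernel in $x$. As long as it is defined, $V_\eps=\ln\E_{C_1-C_\eps}e^{V^{\rm in}+\cR}$ solves
\begin{equation}\label{flow}
-\eps\partial_\eps V=\Delta V+\tfrac12\langle\dot CV',V'\rangle,\qquad\Delta=\partial_h\E_{h\dot C}\big|_{h=0}.
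\end{equation}
Here $V'$ is the gradient and $V''$ will denote the Hessian. Since $|D|\ge\pi\vt$, we have $C_\vt=0$. We therefore have to compute $V_\vt(0)$.

\subsection{Operator Valued Fields}
A \emph{field} is a function $\Psi(x)$ with odd values in $\mathfrak A$ and with modes in $\{|D|\le1\}$. Then $V'(\Psi)$ is a field, and $V''(\Psi)$ is a matrix with even entries in $\mathfrak A$. Such matrices act on $L^2$ functions with values in Fock space, and we give them the operator norm. The gradient $\nabla\Phi=(\partial_j\Phi(x))_{x,j}$ is also such a matrix, and
\[
\nabla V'(\Phi)=V''(\Phi)\nabla\Phi .
\]

For a space-time direction $i$ with period $L_i$, let $\varphi_i=\frac{L_i}{2\pi}e^{2\pi ix_i/L_i}$. Put
\[
{\rm d}(x,x')^2=\sum_i|\varphi_i(x)-\varphi_i(x')|^2,\qquad\varpi_\delta=\big(1+\delta^2{\rm d}(\cdot,x')^2\big)^{-1}.
\]
The metric ${\rm d}$ is comparable to the distance on the torus. With $\varphi,\varphi'$ running over the $\varphi_i$ and $\bar\varphi_i$, define
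\begin{gather*}
\|A\|_{(\eps)}=\|A\|+\eps\sum_\varphi\|[\varphi,A]\|+\eps^2\sum_{\varphi,\varphi'}\|[\varphi,[\varphi',A]]\|,\\
\|\Phi\|_*=\sup_{x'}\sup_{\vt\le\delta\le1}\delta\,\|\varpi_\delta\nabla\Phi\|,\qquad|\xi|=\sup_{x'}\Big\|\int\varpi_\vt^2\,\xi(x)^*\xi(x)\,dx\Big\|^{1/2}.
\end{gather*}
The norm $\|\cdot\|_{(\eps)}$ increases with $\eps$ and is submultiplicative up to a constant. For a Fourier multiplier it is comparable to $\sum_{l\le2}\eps^l\sup|\partial_p^lA|$, where $\partial_p$ denotes difference quotients. In particular $\|\dot C\|_{(\eps)}\le C/\eps$.

\begin{lemma}\label{norms}
Let $f\in C_c^\infty(\mathbb C)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\|\varpi_\delta A\varpi_\delta^{-1}\|\le C\|A\|_{(\eps)}$ for $\delta\le\eps$.
\item $\|\varpi_\delta f(D/\eps)\varpi_\eps^{-1}\|\le C\eps/\delta$ for $\eps\le\delta\le1$.
\item If the values of $\Phi$ have degree at most $d$, then
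\[
\sup_x\|\Phi(x)\|\le C_d\sup_{x'}\|\varpi_1\nabla\Phi\|.
\]
For every field, $C^{-1}\sup_x\|\xi(x)\|\le|\xi|\le C\vt^{-2}\sup_x\|\xi(x)\|$.
\item There are a field $\zeta$, linear in new generators, and a map $\mathbf E$ contracting all matrix norms, such that $\|\zeta\|_*\le C\eps^{1/2}$ and $\mathbf EF(\Psi+s\zeta)=(\E_{s^2\dot C}F)(\Psi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), commute $A$ with the quadratic polynomial $\varpi_\delta^{-1}$, using $[A,ab]=a[A,b]+b[A,a]+[[A,a],b]$.

For (ii), we first show that for a ball $B_R$ with $R\ge1$,
\begin{equation}\label{trace}
\|1_{B_R}1_{|D|\le C\eps}\|\le C'R\eps .
\end{equation}
We may assume that $\eps$ is small. Split the shell $|k^2-1|\le C\eps$ into three parts, with $|k_i|\ge\frac14$ on the $i$-th part. A line parallel to the $i$-th axis meets that part in at most $C\eps L$ lattice points. So restriction to a slab of width $2R$ has norm at most $C(R\eps)^{1/2}$. There are at most $C\eps/\vt$ frequencies, so restriction in time gives the same factor. This proves \eqref{trace}.

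Summing over dyadic balls gives $\|\varpi_\delta1_{|D|\le C\eps}\|\le C\eps/\delta$. Now commute $\varpi_\eps^{-1}$ to the left. The result is a sum of terms $O((\eps{\rm d})^l)f_l$, $l\le2$, with bounded multipliers $f_l$ supported in $|D|\le C\eps$. For $l=0$ use the bound just proved. For $l=1,2$ use $\varpi_\delta(\eps{\rm d})^l\le(\eps/\delta)^l$.

For (iii), note that fields are reproduced by convolution with the rapidly decaying kernel of $\chi(|D|)$. This bounds $\|\xi(x)\|$ by $C|\xi|$, and the row $(\partial_j\Phi(x))_j$ by $C\sup_{x'}\|\varpi_1\nabla\Phi\|$. Apply Lemma \ref{odd} to this row. The upper bound on $|\xi|$ follows from $\int\varpi_\vt^2\le C\vt^{-4}$.

For (iv), attach two new generators $a^*,\tilde a^*$ to each mode. Let $\mathbf E$ be the partial expectation in the product of the states $2^{-1/2}(1+a^*\tilde a^*)\Omega$. This is a Gaussian Grassmann expectation with $\mathbf E\,a^*\tilde a^*=\frac12$. Use $a^*$ for $\zeta$ and $\tilde a^*$ for $\bar\zeta$, with coefficients of modulus $|2\dot C(p)|^{1/2}$ and suitable phases. Then $\|\nabla\zeta\|\le C\eps^{-1/2}$, and (ii) gives the bound on $\|\zeta\|_*$.
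\end{proof}

We say that $\Psi=\Phi+\xi$ has \emph{degree} $d$ and \emph{size} $\|\Phi\|_*+|\xi|$ if the values of $\Phi$ have degree at most $d$. Nothing is assumed about the degree of $\xi$. We always decompose the drift as
\begin{equation}\label{driftsplit}
\dot CV'(\Psi)=\dot CV'(\Phi)+\int_0^1\dot CV''(\Phi+s\xi)\,\xi\,ds .
\end{equation}
Suppose that $\|\dot CV''(\Phi+s\xi)\|_{(\eps)}\le a$ for $0\le s\le1$. Then
\begin{equation}\label{drift}
\|\dot CV'(\Phi)\|_*\le Ca\|\Phi\|_*,\qquad|\dot CV'(\Psi)-\dot CV'(\Phi)|\le Ca|\xi| .
\end{equation}
Lemma \ref{norms}(i) gives the second bound, and the range $\delta\le\eps$ of the first. For $\delta\ge\eps$, choose $f$ with $f(D/\eps)\dot C=\dot C$. Then by (i) and (ii),
\[
\delta\|\varpi_\delta\dot CV''\nabla\Phi\|\le\delta\,\|\varpi_\delta f\varpi_\eps^{-1}\|\,\|\varpi_\eps\dot CV''\varpi_\eps^{-1}\|\,\|\varpi_\eps\nabla\Phi\|\le Ca\|\Phi\|_* .
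\]

\subsection{The Approximate Solution}
Fix $y/g$ and write $\sigma=\sum_{j=1}^Kg^j\sigma_j$. Solve \eqref{flow} with initial value $V^{\rm in}$ as a formal series $\sum_jg^jV^j$. By induction, $V^j$ has degree at most $4j$. Let $V^j_n$ be its part of degree $2n$. By symmetry, its quadratic part is a scalar multiplier $\Sigma^j_\eps(p)$.

\begin{lemma}\label{finite}
There are real $\sigma_j=O(\ell^C)$, independent of $L$ and with $g^j\sigma_j$ a homogeneous polynomial in $y$, such that for $j\le K$ and large $L$,
\begin{align}
\|(V^j_n)''(\Psi)\|_{(\eps)}&\le C_d\,\ell^C\eps^{2-n}\qquad(n\ge2),\label{hess}\\
\|\chi(|D|/\eps)\Sigma^j_\eps\|_{(\eps)}&\le C\ell^C\eps.\label{self}
\end{align}
Here $\Psi$ is any field of any degree $d$ and of size at most $1$.
\end{lemma}
\begin{proof}
We use induction upward in $j$ and downward in $n$, for all $d$ at once. The constant $\sigma_j$ does not enter $V^j_n$ for $n\ge2$. At $\eps=1$ the kernels have integrable second moments, so \eqref{hess} follows from Lemma \ref{norms}(iii) and Schur's test.

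Let $n\ge1$. We claim that the part of order $j$ and degree $2n$ on the right of \eqref{flow} has Hessian bounded by $C_d\ell^C\eps^{2-n}$ in $\|\cdot\|_{(\eps)}$. For the loop term,
\[
(\Delta V^j_{n+1})''(\Psi)=\tfrac12\partial_s^2\,\mathbf E\,(V^j_{n+1})''(\Psi+s\zeta)\big|_{s=0}.
\]
Cauchy's estimate on $|s|=\eps^{-1/2}$ bounds this by $C_d\ell^C\eps\cdot\eps^{1-n}$.

A tree term involves two polynomials $A,B$ of lower order, of degrees $2n_1,2n_2$ with $n_1+n_2=n+1$. Its Hessian consists of $A''\dot CB''$, of $\partial_sA''(\Psi+s\dot CB'(\Psi))|_{s=0}$, and of the same terms with $A,B$ exchanged. The first is bounded by
\[
C_d\ell^C\eps^{2-n_1}\eps^{-1}\eps^{2-n_2}=C_d\ell^C\eps^{2-n}.
\]
A quadratic factor stands next to $\dot C$, so \eqref{self} suffices for it. The second vanishes if $n_1=1$. Otherwise, by \eqref{drift}, $\dot CB'(\Psi)$ has degree $(2n_2-1)d$ and size at most $C_d\ell^C\eps^{1-n_2}$. Cauchy's estimate then gives the same bound. This proves the claim.

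For $n\ge2$, integrate the claim over the scales from $\eps$ to $1$ and use the monotonicity of the norms. This gives \eqref{hess}, with one more factor $\ell$ if $n=2$.

For $n=1$ the claim says that $|\partial_p^l\,\eps\partial_\eps\Sigma^j_\eps|\le C\ell^C\eps^{1-l}$ for $l\le2$. Provided that $\sigma_j=O(\ell^C)$, it follows that
\begin{equation}\label{sigma}
|\Sigma^j_\eps-\Sigma^j_\vt|\le C\ell^C\eps,\qquad|\partial_p\Sigma^j_\eps|\le C\ell^C,\qquad|\partial_p^2\Sigma^j_\eps|\le C\ell^C/\eps .
\end{equation}
At fixed $\vt$, all kernels of $V^j$ are built from Riemann sums of smooth compactly supported functions. So $\Sigma^j_\vt$ converges uniformly, as $L\to\infty$, to a function $\Sigma(\omega,|k|)$. The kernels are real, so $\Sigma(-\omega,|k|)=\overline{\Sigma(\omega,|k|)}$.

The function $\Sigma$ depends on $\sigma_j$ only through the term $-2\sigma_jk^2\theta_2$. Choose $\sigma_j$ so that ${\rm Re}\,\Sigma(\pi\vt,1)=0$. Then $\sigma_j=O(\ell^C)$, and $g^j\sigma_j$ is a homogeneous polynomial in $y$. The Lipschitz bound in \eqref{sigma}, applied between $\pm\pi\vt$, gives $|{\rm Im}\,\Sigma(\pi\vt,1)|\le C\ell^C\vt$. Hence $|\Sigma|\le C\ell^C|D|$. For large $L$ we have $|\Sigma^j_\vt-\Sigma|\le\vt$, and \eqref{self} follows from \eqref{sigma}.
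\end{proof}

\subsection{The Remainder}
\begin{proof}[Proof of Proposition \ref{prop3}]
Put $U=\sum_{j\le K}g^jV^j$ and $F(y)=\lim_L\vt L^{-3}U_\vt(0)$. The coefficients of $F$ are $O(\ell^C)$ by \eqref{self}. Since $\ell\le K\ln(1/g)$, the quantity $g\ell^C$ is small for each fixed $C$.

Let $Y=V-U$. At $\eps=1$ we have $\|Y\|_h\le2g^K$. By \eqref{flow},
\begin{equation}\label{rem}
-\eps\partial_\eps Y'=\Delta Y'+Y''\dot CV'+U''\dot CY'+S',
\end{equation}
where
\[
S=\tfrac12\sum_{\substack{i,j\le K\\i+j>K}}g^{i+j}\langle\dot C(V^i)',(V^j)'\rangle .
\]
Let $\mathcal D_\eps$ be the set of fields
\[
\Psi=\sum_{j=0}^Kg^j\Phi_j+\xi,\qquad\deg\Phi_j\le4j+1,\quad\|\Phi_j\|_*\le A_j\eps^{1/2},\quad|\xi|\le\eps^{1/2}.
\]
The numbers $A_0=O(1)$ and $A_j=O(\ell^C)$ are chosen below. These sets increase with $\eps$, and their elements have size at most $C\eps^{1/2}$. Put $M(\eps)=\sup_{\mathcal D_\eps}|Y_\eps'(\Psi)|$. If $h$ is large, Lemma \ref{norms}(iii) gives $M(1)\le Cg^K\vt^{-2}$.

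By Lemma \ref{finite} and its bound for tree terms, on $\mathcal D_\eps$ we have
\begin{equation}\label{onD}
\|\dot CU''\|_{(\eps)}+\|U''\dot C\|_{(\eps)}\le Cg\ell^C,\qquad\|S''\|_{(\eps)}\le Cg^{K+1}\ell^C\eps .
\end{equation}
Write $\Phi=\sum g^j\Phi_j$. Then $\|\varpi_1\nabla S'(\Phi)\|\le\|\varpi_\eps S''\nabla\Phi\|\le Cg^{K+1}\ell^C$. Splitting $S'(\Psi)$ as in \eqref{driftsplit} and using Lemma \ref{norms}(iii), we get
\begin{equation}\label{source}
|S'(\Psi)|\le Cg^{K+1}\ell^C\vt^{-2}.
\end{equation}

\emph{Step 1: invariance of the domains.} Suppose that $M(\eps)\le g^{K/4}\vt^2$. We show that for small $t>0$ and $\Psi\in\mathcal D_{\eps e^{-t}}$,
\begin{equation}\label{inv}
\Psi^+:=\Psi+\sqrt t\,\zeta+t\,\dot CV_\eps'(\Psi)\in\mathcal D_\eps .
\end{equation}
Add $\sqrt t\,\zeta$ to $\Phi_0$. The two fields use different generators, so
\[
\|\Phi_0+\sqrt t\,\zeta\|_*^2\le A_0^2\eps e^{-t}+Ct\eps\le A_0^2\eps
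\]
if $A_0$ is large.

Next expand $\dot CU'(\sum g^i\Phi_i)=\sum_{j\ge1}g^jb_j$. The field $b_j$ has degree at most $4j+1$ and depends only on the $\Phi_i$ with $i<j$. A term of degree $2n$ in $U$ contributes the power $\eps^{1-n}\eps^{(2n-1)/2}=\eps^{1/2}$. So Lemma \ref{finite}, \eqref{drift} and polarization give
\[
\|b_j\|_*\le C\ell^C\Big(1+\sum_{i<j}A_i\Big)^C\eps^{1/2}.
\]
For $1\le j\le K$, define $A_j$ recursively so that the right side equals $\frac14A_j\eps^{1/2}$, and add $tb_j$ to $\Phi_j$. The required bound persists because $e^{-t/2}+t/4\le1$.

The rest of the drift is added to $\xi$. By \eqref{drift}, \eqref{onD} and Lemma \ref{norms},
\begin{align*}
\Big|\sum_{j>K}g^jb_j+\dot C\big(U'(\Psi)&-U'(\Phi)\big)+\dot CY'(\Psi)\Big|\\
&\le Cg^{K+1}\ell^C\vt^{-2}+Cg\ell^C\eps^{1/2}+C\eps^{-1}M(\eps).
\end{align*}
For small $g$ this is at most $\frac14\eps^{1/2}$, which proves \eqref{inv}.

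\emph{Step 2: the bound on $M$.} By Taylor's formula and \eqref{rem},
\[
Y'_{\eps e^{-t}}(\Psi)=\mathbf E\,Y'_\eps(\Psi^+)+t\,(U''\dot CY_\eps'+S')(\Psi)+O(t^2).
\]
All these functions are polynomials in finitely many modes. So the $O(t^2)$ term is uniform for $\Psi\in\mathcal D_1$ and for $\eps$ in a compact interval on which $V$ exists. It may depend on $L$ and $\vt$. Under the assumption of Step 1, \eqref{onD}--\eqref{inv} give
\[
M(\eps e^{-t})\le(1+Ctg\ell^C)M(\eps)+Ctg^{K+1}\ell^C\vt^{-2}+O(t^2).
\]
Iterate this from $\eps=1$, at most $\ell/t$ times, with $t$ small. We obtain
\[
M(\eps)\le Cg^K\vt^{-2}\le Cg^{K/2}\vt^3 .
\]
This is stronger than the assumption of Step 1, which therefore holds at every step.

The set $\mathcal D_\vt$ contains a small multiple of the field whose modes are distinct generators. So $M$ bounds all nonconstant coefficients of $Y$. The solution of the finite-dimensional equation \eqref{flow} therefore exists down to $\eps=\vt$.

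\emph{Step 3: the constant term.} Let $Y_{\rm qu}$ be the quadratic part of $Y$. We have
\[
-\eps\partial_\eps Y(0)=\Delta Y(0)=\tfrac12\mathbf E\langle\zeta,Y_{\rm qu}'(\zeta)\rangle .
\]
Since $s\zeta\in\mathcal D_\eps$ for $|s|=1$, Cauchy's estimate gives $|Y_{\rm qu}'(\zeta)|\le M(\eps)$. By Lemma \ref{norms}(iii), $|\Delta Y(0)|\le C\vt^{-1}L^3M(\eps)$. Integrating over the scales, we find
\[
\vt L^{-3}|V_\vt(0)-U_\vt(0)|\le2g^K+C\ell\,g^{K/2}\vt^3\le Cg^{K/2}.\qedhere
\]
\end{proof}

\end{document}
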